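\documentclass{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}
\newcommand{\B}{\mathbb{B}_n}
\newcommand{\C}{\mathbb{C}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\db}{\overline{\partial}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\dist}{\operatorname{dist}}

\begin{document}
\title[The Corona Theorem on the critical line]{The Corona Theorem on the
critical line of Besov-Sobolev spaces on the unit ball in $\mathbb{C}^n$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The Drury-Arveson space is the case $p=2$ of the Besov-Sobolev spaces
$B_p^{1/p}$ on the unit ball in $\C^n$. We show that for $n\ge2$ the
multiplier algebra of $B_p^{1/p}$ has no corona when $p>2$, and has a corona
when $1<p<2$. Both proofs extend off this line. As a result, the corona
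theorem holds for the multipliers of $B_p^\sigma$ exactly when $p\sigma<1$,
or $p\sigma=1$ and $p\ge2$.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The corona theorem is said to hold for an algebra of bounded holomorphic
functions on the ball $\B$ if, whenever $g_1,\dots,g_N$ in the algebra satisfy
\begin{equation}\label{data}
|g_1(z)|^2+\dots+|g_N(z)|^2\ge\delta^2>0,\qquad z\in\B,
\end{equation}
the algebra also contains $f_1,\dots,f_N$ with
\begin{equation}\label{bezout}
g_1f_1+\dots+g_Nf_N=1 .
\end{equation}
Carleson \cite{Car} proved this for $H^\infty$ of the disk in 1962. In higher
dimensions, Costea, Sawyer and Wick \cite{CSW} proved it for the multipliers
of $B_2^\sigma(\B)$ with $0\le\sigma\le\frac12$. The endpoint $B_2^{1/2}$ is
the Drury-Arveson space $H_n^2$. Their passage from the space to its
multipliers uses the complete Pick property, and they left the case $p\ne2$
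open. Recently Pan, Wang and Yu \cite{PWY} showed that the corona theorem
fails for $H^\infty(\B)$ when $n\ge2$.

The $L^p$ analogues of $H_n^2$ lie on the critical line $p\sigma=1$. Our main
result decides the corona problem on this line.

\begin{theorem}\label{critical}
Let $n\ge2$ and $1<p<\infty$. The corona theorem holds for the multiplier
algebra of $B_p^{1/p}(\B)$ if and only if $p\ge2$.
\end{theorem}

The arguments become simpler away from the line, and so they cover the whole
scale.

\begin{theorem}\label{all}
Let $n\ge2$, $1<p<\infty$ and $\sigma\ge0$. The corona theorem holds for the
multiplier algebra of $B_p^\sigma(\B)$ if and only if $p\sigma<1$, or
$p\sigma=1$ and $p\ge2$.
\end{theorem}

We consider finitely many generators, and we do not track the dependence of
the solutions on $\delta$.

\section{The corona problem for Besov-Sobolev multipliers}

Let $\rho(z)=1-|z|^2$, let $d\lambda=\rho^{-n-1}dV$, and let $R$ be the radial
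derivative. A holomorphic function $h$ belongs to $B_p^\sigma$ if
$\rho^{m+\sigma}R^mh\in L^p(\lambda)$ for one, and hence every, integer
$m\ge1$ with $m>n/p-\sigma$. A measure $\mu$ is \emph{Carleson} if
$B_p^\sigma\subset L^p(\mu)$. Write $\mathcal C$ for the class of functions
$u\ge0$ such that $u\rho^{p\sigma}d\lambda$ is Carleson. We use the following
criterion of Ortega and F\`abrega \cite[Section 3]{OF}:
\begin{equation}\label{OF}
g\text{ is a multiplier of }B_p^\sigma\iff
g\in H^\infty\text{ and }|\rho^mR^mg|^p\in\mathcal C .
\end{equation}

The case $(p,\sigma)=(2,\frac12)$ of Theorems \ref{critical} and \ref{all} is
the main theorem of \cite{CSW}. The next two theorems supply all other cases.

\begin{theorem}\label{pos}
Let $n\ge1$. Suppose that $p\sigma<1$, or that $p\sigma=1$ and $p>2$. Then
multipliers of $B_p^\sigma$ satisfying \eqref{data} admit multipliers
satisfying \eqref{bezout}.
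\end{theorem}

\begin{theorem}\label{neg}
Let $n\ge2$. Suppose that $p\sigma=1$ and $p<2$, or that $p\sigma>1$. Then
there are two multipliers of $B_p^\sigma$ satisfying \eqref{data} for which
\eqref{bezout} has no solution in multipliers. If $p\sigma>1$, it has no
bounded holomorphic solution.
\end{theorem}

\subsection{Prior results}

The equation $\sum g_jf_j=h$ can be solved within $B_p^\sigma$ for all $p$ and
$\sigma$ by \cite{CSW}, which builds on \cite{OF} and \cite{AC}. Theorem
\ref{neg} shows that this ``baby corona theorem'' does not imply the corona
theorem, even on the critical line. For results on the disk see \cite{Tol} and
the account in \cite{SW}. When $p\sigma>n$ the multiplier algebra is
$H^\infty$, and there Theorem \ref{neg} is the result of \cite{PWY}.

Several ideas below have a history. Bounded families of local solutions occur
in Berndtsson and Ransford \cite{BR}. Damping by the exponential of a
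potential is due to Jones \cite{Jon}. Section \ref{potential} adapts the
nonhomogeneous Cotlar inequality of \cite{NTV}; see \cite{VW} for such methods
on the ball. We owe to \cite{PWY} the suggestion to look for an obstruction at
pairs of points. That paper also plants small copies of the data along curves
on which the data are constant. The use of Hartogs extension to produce a
corona goes back to Sibony \cite{Sib}.

\subsection{Plan of the paper}

Sections \ref{weights}--\ref{koszul} prove Theorem \ref{pos}. For the usual
smooth solution $\overline g/|g|^2$, the $\db$ derivative is of first order in
$dg$. This is too large when $p>2$, since the hypothesis controls only $p$th
powers. In Section \ref{almost} we construct a smooth solution whose $\db$ is
dominated by such $p$th powers. Section \ref{potential} provides a holomorphic
weight that damps this error, and Section \ref{koszul} removes the error with
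the Koszul complex.

Sections \ref{siegel}--\ref{example} prove Theorem \ref{neg}. When $p<2$, the
value of a multiplier at a point is nearly reproduced by a probability density
with very small support. This lets us repeat a given configuration so often
that every solution is nearly constant along a fiber of the data in some copy,
while the multiplier norm stays bounded. Treating one fiber after another
forces a solution to be a holomorphic function of the data, which is
impossible. The appendix contains three technical proofs.

\section{Carleson measures and tempered weights}\label{weights}

Put $\rho(z,w)=|1-\langle z,w\rangle|$, $B(a,r)=\{z:\rho(z,a)<r\}$ and
\[
D(z,w)=\frac{\rho(z,w)^2}{\rho(z)\rho(w)}=\frac1{1-|\varphi_z(w)|^2},
\]
where $\varphi_z$ is the usual involution. We use the following standard facts
\cite{Zhu}. The function $\rho(z,w)^{1/2}$ satisfies the triangle inequality,
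$\rho(z)\le2\rho(z,w)$, and $D(z,u)\le4D(z,w)D(w,u)$. For $s>n$ we have
$\int_{B(a,r)}\rho^sd\lambda\lesssim r^s$ and
$\int D(z,\cdot)^{-s}d\lambda\lesssim1$.

Let $k(z)$ be the largest integer with $2^{-k(z)}\ge\rho(z)/4$, and put
$z^k=(1-2^{-k})z$. Sums over $k$ run from $0$ to $k(z)$. The shells
$A_k(z)=\{w:2^{-k}\le\rho(z,w)<2^{1-k}\}$ cover the ball. Call $u\ge0$
\emph{$L$-tempered} if $u(w)\lesssim D(z,w)^Lu(z)$. On $A_k(z)$ we have
$D(w,z^k)\lesssim2^{-k}/\rho(w)$. So for $L$-tempered $u$ and $s>L+n$,
\begin{equation}\label{shell}
\int_{A_k(z)}\Big(\frac{\rho(w)}{\rho(z,w)}\Big)^s
\frac{u(w)\,d\lambda(w)}{|\varphi_z(w)|^{2n-1}}\lesssim u(z^k).
\end{equation}

Fix $L_0=n+p\sigma+1$, $L_1=p(L_0+1)+L_0$ and an integer $m\ge10L_1$. For
$h\in B_p^\sigma$ let $\mathsf h=c\rho^m\prod_{j=m+1}^{2m}(R+j)h$. With the
right constant $c$, the Bergman reproducing formula gives
\begin{equation}\label{rep}
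h(w)=\int\mathsf h(z)\overline{E(z,w)}\rho(z)\,d\lambda(z),\qquad
E(z,w)=\frac{\rho(z)^m}{(1-\langle z,w\rangle)^{m+1}} .
\end{equation}
We have $\|h\|^p\approx\int|\mathsf h|^p\rho^{p\sigma}d\lambda$, and the
integral in \eqref{rep} maps all of $L^p(\rho^{p\sigma}\lambda)$ boundedly
into $B_p^\sigma$. Define
\[
H(z)^p=\int|\mathsf h(w)|^pD(z,w)^{-pL_0}d\lambda(w),\qquad
H^*(z)=\max_kH(z^k).
\]
Then $|\mathsf h|\lesssim H$ by subharmonicity, and
$\int H^p\rho^{p\sigma}d\lambda\lesssim\|h\|^p$. The function $H$ is
$L_0$-tempered, and hence
$H^*(w)\lesssim(\rho(z,w)/\rho(w))^{L_0}H^*(z)$. We also have
\begin{equation}\label{holder}
|E(u,z)-E(u,w)|\lesssim\big(|E(u,z)|+|E(u,w)|\big)
\big(\rho(z,w)/\rho(u)\big)^{1/2}.
\end{equation}
With \eqref{shell} this gives $|h(z)-h(w)|\lesssim H^*(z)$ when
$D(z,w)\lesssim1$. Chaining along the points $z^k$ and $w^k$ yields
\begin{equation}\label{diff}
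|h(z)-h(w)|\lesssim(1+\log D(z,w))\,(H^*(z)+H^*(w)).
\end{equation}

Suppose that $\mu(B(a,r))\lesssim r^t$ for all $a$ and $r$. The sum below is at
most a multiple of the integral of $H^p\rho^{p\sigma-t}d\lambda$ over
$\{w:\rho(z,w)\lesssim\rho(w)\}$. So Fubini's theorem gives
\begin{equation}\label{simple}
\int\sum_k2^{k(t-p\sigma)}H(z^k)^p\,d\mu(z)\lesssim\|h\|^p .
\end{equation}
Testing on kernels shows that a Carleson measure satisfies this growth
condition with $t=p\sigma$. In that case \eqref{simple} bounds $H^*$ in
$L^p(\mu)$.

A \emph{majorant} of a holomorphic function $F$ is a bounded $L_1$-tempered
function $b\gtrsim\rho^{L_1}$ with $b^p\in\mathcal C$ and
$\rho^j|R^jF|\lesssim b^{j/m}$ for $1\le j\le m$.

\begin{lemma}\label{majorant}
Let $F$ be a Bloch function, let $c_1,\dots,c_m\ge0$, and put
$F_j=\prod_{i\le j}(R+c_i)F$. If $|\rho^mF_m|^p\in\mathcal C$, then $F$ has a
majorant. In particular, every multiplier has one.
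\end{lemma}

\begin{proof}
Let $u=|\rho^mF_m|^p+\rho^{mp}\in\mathcal C$, and put
$b(z)^p=\int u(w)D(z,w)^{-L_1}d\lambda(w)$. Then $b$ is bounded and tempered,
and $b\gtrsim\rho^m|F_m|+\rho^{L_1}$. By \eqref{diff},
\[
\int|h(z)|^p\rho(z)^{p\sigma}D(z,w)^{-L_1}d\lambda(z)
\lesssim\rho(w)^{p\sigma}\big(|h(w)|+H^*(w)\big)^p .
\]
Hence $b^p\in\mathcal C$ by \eqref{simple}. We recover $F_j$ from $F_{j+1}$ by
integrating along radii. Since
$b(rz)^{j/m}\lesssim(\rho(rz)/\rho(z))^{j/2}b(z)^{j/m}$, downward induction
gives $\rho^j|F_j|\lesssim b^{j/m}$ for $j\ge1$. Finally, $R^jF$ is a linear
combination of $F,F_1,\dots,F_j$. The lower order terms are controlled because
$\rho^{1/2}\lesssim b^{1/m}$ and $|F|\lesssim\rho^{-1/2}$.
\end{proof}

\section{An almost holomorphic solution}\label{almost}

Fix multipliers $g=(g_1,\dots,g_N)$ with $\delta\le|g|\le1$, and a majorant $b$
of $g$. Through Section \ref{koszul}, constants may depend on $g$. Forms are
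measured in the Bergman metric
$|v|_z^2=|v|^2/\rho(z)+|\langle v,z\rangle|^2/\rho(z)^2$. It satisfies
\begin{equation}\label{metric}
|v|_w\lesssim\frac{\sqrt{\rho(z)\rho(z,w)}}{\rho(w)}|v|_z,\qquad
|w-z|_w=\frac{\rho(z,w)|\varphi_z(w)|}{\rho(w)} .
\end{equation}
Let $T$ be the Lie derivative along the rotations $z\mapsto e^{i\theta}z$, so
that $T=iR$ on holomorphic functions. Call a form $\omega$ \emph{$b$-regular}
if $T^j\omega$ is continuous and $\rho^j|T^j\omega|\lesssim b^{j/m}$ for
$0\le j\le m$. Products of regular forms are regular. Define the bounded
tempered function
\[
e(z)=\sum_k2^{(k-k(z))/4}b(z^k)^p .
\]

\begin{proposition}\label{Phi}
There is a smooth map $\Phi:\B\to\C^N$ with $g\cdot\Phi=1$ such that $\Phi$ and
$\db\Phi$ are $b$-regular and $|\db\Phi|\lesssim e$.
\end{proposition}

We follow $g$ along each radius while carrying a local holomorphic solution of
$y\cdot P(y)=1$. We change this solution only by terms that vanish to high
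order at the current point.

\subsection{Changing local solutions}

Let $\Sigma=\{x\in\C^N:\delta\le|x|\le1\}$ and $\eta=\delta/10$, and fix an
integer $\ell\ge mp+1$. Choose finitely many points $\xi_j\in\Sigma$ and smooth
functions $\kappa_j,\pi_j,\theta_j:\C^N\to[0,1]$ as follows.
\begin{itemize}
\item $\kappa_j$ is supported in $|x-\xi_j|<\eta$, and $\sum\kappa_j=1$ near
$\Sigma$.
\item $\pi_j=0$ for $|x-\xi_j|\le2\eta$, and $\pi_j=1$ for
$|x-\xi_j|\ge3\eta$.
\item $\theta_j=1$ for $|x-\xi_j|\le8\eta$, and $\theta_j=0$ for
$|x-\xi_j|\ge9\eta$.
\end{itemize}
The function $c_j(y)=\overline{\xi_j}/(y\cdot\overline{\xi_j})$ is holomorphic
for $|y-\xi_j|<\delta$. Let $\Lambda_y$ denote contraction with $y$ on the
exterior algebra of $\C^N$. Then $\Lambda_yc_j=1$ and
$\Lambda_y(c_i\wedge c_j)=c_j-c_i$.

Fix an inner product on the space $\mathcal P$ of $\bigwedge^2\C^N$-valued
polynomials of degree at most $2\ell$. For a holomorphic germ $B$ at $x$, let
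$\Pi_xB$ be the element of $\mathcal P$ of least norm with
$\Pi_xB-B=O(|y-x|^\ell)$. On $\mathcal P$, the map $\Pi_x$ is an orthogonal
projection that depends smoothly on $x$. If $x\ne x'$, then the kernels of
$\Pi_x$ and $\Pi_{x'}$ span $\mathcal P$ by Hermite interpolation. So their
ranges meet only in $0$, and compactness gives $\vartheta<1$ with
\begin{equation}\label{contract}
\|\Pi_{x'}\Pi_x\|\le\vartheta,\qquad x,x'\in\Sigma,\ |x-x'|\ge\eta .
\end{equation}

A \emph{state} is an element
$S=\sum_j(s_j,B_j)_j$ of $\bigoplus_j(\C\oplus\mathcal P)$. It \emph{lives
within $r$ of $x$} if its $j$th component vanishes whenever $|\xi_j-x|>r$. Put
\[
P(S;y)=\sum_j\big(s_j\theta_j(y)c_j(y)+\Lambda_yB_j(y)\big).
\]
Define a linear map $A(x)$ on states, depending smoothly on $x$, by
\[
A(x)(s,B)_j=(1-\pi_j(x))(s,B)_j+\pi_j(x)\sum_i\kappa_i(x)
\big(s,\Pi_x[B+s\theta_j(x)\,c_i\wedge c_j]\big)_i .
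\]
It preserves $\sum s_j$, and $A(x)S$ always lives within $3\eta$ of $x$. It has
two further properties.

\emph{Flatness.} If $S$ lives within $6\eta$ of $x$, then
\begin{equation}\label{flat}
|P(A(x)S-S;y)|\lesssim\|S\|\,|y-x|^\ell,\qquad|y-x|<\eta .
\end{equation}
Indeed, $sc_i+\Lambda_y(B+s\,c_i\wedge c_j)=sc_j+\Lambda_yB$. If $S$ lives
within $5\eta$ of $x$, then differentiating in $x$ shows that
$P(A'(x)S;y)$ satisfies the same bound with exponent $\ell-1$.

\emph{Stability.} All finite products of maps $I+\chi(A(x)-I)$, with
$0\le\chi\le1$ and $x\in\Sigma$, are uniformly bounded. Indeed, such a product
sends $(s,B)_j$ to a convex combination of the outcomes of finite sequences of
index changes. A change to the index $i$ occurs at a point within $\eta$ of
$\xi_i$. The next change occurs at distance at least $2\eta$ from $\xi_i$. By
\eqref{contract}, the successive polynomials therefore satisfy
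$\|B_{\mathrm{new}}\|\le\vartheta\|B_{\mathrm{old}}\|+C|s|$ after the first
change.

\subsection{Proof of Proposition \ref{Phi}}

For small $\varepsilon>0$ let $r_l=1-(1-\varepsilon)^l$ and $x_l(z)=g(r_lz)$.
Let $\chi$ be smooth, with values in $[0,1]$, equal to $0$ on $[0,1]$ and to
$1$ on $[2,\infty)$. Put
\[
\chi_l(z)=\chi\Big(\frac{1-r_l}{\varepsilon\rho(z)}\Big),\qquad
A_l=I+\chi_l\,(A(x_l)-I).
\]
By the Schwarz-Pick lemma we can fix $\varepsilon$ so that
$|x_{l+1}-x_l|\le\eta/4$, and so that $|x_l-g|\le\eta/4$ wherever
$\chi_l\ne1$. Let $S_0=(1,0)_j$, where $|\xi_j-g(0)|<\eta$, and put
$S_l=A_lS_{l-1}$. Let $l(z)$ be the last index with
$1-r_l\ge\varepsilon\rho(z)$. Then $S_l(z)$ equals a fixed state $S(z)$ for
$l\ge l(z)$. Moreover $S_{l-1}$ lives within $4\eta$ of $x_l$, and $S$ lives
within $4\eta$ of $g$. Define
\[
\Phi(z)=P(S(z);g(z)).
\]
Then $g\cdot\Phi=1$ and $\db\Phi=P(\db S;g)$.

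For $l\le l(z)$ put $\delta_l=(\rho(z)/(1-r_l))^{1/2}$, so that
$\sum\delta_l\lesssim1$. By \eqref{metric},
$|dx_l|+|d\chi_l|\lesssim\delta_l$. Since $T\chi_l=0$ and $b$ is tempered,
Cauchy's estimates give
\[
\rho^j|T^jA_l|+\rho^j|T^j\db A_l|\lesssim\delta_l\,b^{j/m},\qquad1\le j\le m .
\]
Leibniz' rule and stability show that $S$ and $\db S$ are $b$-regular. Hence so
are $\Phi$ and $\db\Phi$.

It remains to estimate
\[
\db\Phi=\sum_{l\le l(z)}P\big(A_{l(z)}\cdots A_{l+1}(\db A_l)S_{l-1};g\big).
\]
Let $\omega_l=\max_{l\le l'\le l(z)}|x_{l'}-g|$. We claim that the $l$th term
is $O(\delta_l(l(z)-l+1)\omega_l^{\ell-1})$. If $\omega_l\ge\eta/2$, this
follows from stability. Otherwise $(\db A_l)S_{l-1}$ and its successive images
live within $5\eta$ of every $x_{l'}$ with $l'\ge l$. Then flatness gives
$P((\db A_l)S_{l-1};g)=O(\delta_l\omega_l^{\ell-1})$, and each later factor
changes this value by $O(\delta_l\omega_l^\ell)$. This proves the claim.

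If $2^{-k_0}\approx1-r_l$, then integrating $Rg$ along the radius gives
$\omega_l\lesssim\sum_{k\ge k_0}b(z^k)^{1/m}$. Since $\ell-1\ge mp$ and $b$ is
bounded,
\[
|\db\Phi(z)|\lesssim\sum_{k_0}2^{(k_0-k(z))/2}(k(z)-k_0+1)^{\ell}
\sum_{k\ge k_0}b(z^k)^p\lesssim e(z).\qquad\square
\]

\section{A holomorphic potential}\label{potential}

Assume the hypotheses of Theorem \ref{pos}. Put $d\lambda'=\rho\,d\lambda$ and
$d\mu=b^pd\lambda'$. Since $p\sigma\le1$, we have $\mu(B(a,r))\lesssim r$.
Define
\[
V(z)=\int\frac{d\mu(w)}{1-\langle z,w\rangle},\qquad
\mathcal T\phi(z)=\int E(z,w)\phi(w)\,d\mu(w),\qquad
\mathsf d=|\mathcal T1|.
\]
The growth condition shows that $V$ is a Bloch function and that
$\int|E(z,w)|d\mu(w)\lesssim1$.

\begin{proposition}\label{V}
The function $V$ has a majorant, and there is $c_0>0$ such that
\begin{equation}\label{damp}
\re V(z)-\re V(z^k)\ge c_0\sum_{j=k}^{k(z)}b(z^j)^p-C .
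\end{equation}
\end{proposition}

\begin{proof}
Let $B=B(z,C2^{-k})$ with $C$ large. For $w\notin B$ the kernels at $z$ and at
$z^k$ differ by $O(2^{-k}\rho(z,w)^{-2})$, which has bounded integral. The
contribution of $B$ to $V(z^k)$ is $O(2^k\mu(B))=O(1)$. Finally,
$\re(1-\langle z,w\rangle)^{-1}\ge(1-|w|)\rho(z,w)^{-2}$. Integrating this over
the unit Bergman balls about the points $z^j$, $j\ge k$, proves \eqref{damp}.

Since $m!\,\mathsf d=\rho^m|\prod_{j=1}^m(R+j)V|$, Lemma \ref{majorant} reduces
the first assertion to $\mathsf d^p\in\mathcal C$. If $p\sigma<1$, then
\eqref{shell} and \eqref{diff} give
\begin{align*}
\int|E(z,w)||h(z)|^p\rho(z)^{p\sigma}d\lambda(z)
&\lesssim\sum_k2^{k(1-p\sigma)}\big(|h(w)|+(k(w)-k+1)H^*(w)\big)^p\\
&\lesssim\rho(w)^{p\sigma-1}\big(|h(w)|+H^*(w)\big)^p .
\end{align*}
Integrate against $\mu$, and use $\mathsf d^p\lesssim\mathsf d$ together with
\eqref{simple}. This settles the case $p\sigma<1$. The critical case occupies
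the rest of this section.
\end{proof}

\subsection{The critical case}

Let $p\sigma=1$ and $p>2$. By \eqref{rep} and duality, the statement that
$\mu$ is Carleson is equivalent to
\begin{equation}\label{dual}
\mathcal T:L^{p'}(\mu)\to L^{p'}(\lambda')\quad\text{is bounded}.
\end{equation}
Put $d\nu=\mathsf d^{p'}d\lambda'$ and $\omega=\mu+\nu$. We first note that
\begin{equation}\label{test}
\nu(B(a,r))\lesssim\int\min\{1,r/\rho(w,a)\}^{m+1}d\mu(w).
\end{equation}
To see this, apply \eqref{dual} to the indicator of $B(a,16r)$. On $B(a,r)$,
the remaining part of $\mathcal T1$ is bounded, and it is at most a multiple of
$\rho^m\int_{\rho(w,a)\ge16r}\rho(w,a)^{-m-1}d\mu(w)$. Integration gives
\eqref{test}. In particular $\nu(B(a,r))\lesssim r$.

Fix $h\in B_p^\sigma$ and define $G$ by
\[
G\,d\omega=(|h|+H^*)\,d\mu+|\mathsf h|\,\mathsf d\,d\lambda' .
\]
Since $p(1-p')=-p'$, we have $\|G\|_{L^p(\omega)}\lesssim\|h\|$. By the Vitali
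covering lemma, the operator
\[
\mathcal MG(a)=\sup_{r>\rho(a)}\frac1{\omega(B(a,9r))}\int_{B(a,r)}G\,d\omega
\]
is of weak type $(1,1)$, and hence is bounded on $L^p(\omega)$. We claim that
\begin{equation}\label{cotlar}
|h(a)|\lesssim\mathcal MG(a)+\big(1+\log^+(1/\mathsf d(a))\big)H^*(a).
\end{equation}
Because $p>p'$, the function $\mathsf d^{p-p'}(1+\log^+(1/\mathsf d))^p$ is
bounded. So \eqref{cotlar} and \eqref{simple} give
\[
\int|h|^p\mathsf d^pd\lambda'\lesssim
\int\big((\mathcal MG)^p+(H^*)^p\big)d\nu\lesssim\|h\|^p,
\]
as required.

To prove \eqref{cotlar}, choose $r=2^i\rho(a)$, $i\ge1$, so as to maximize
$r^{-2}\mu(B(a,r))$. With \eqref{test} this choice gives
\begin{equation}\label{doubling}
\omega(B(a,sr))\lesssim s^2\mu(B(a,r))\quad(s\ge1),\qquad
\mathsf d(a)\lesssim\frac{4^{-i}\mu(B(a,r))}{\rho(a)}\lesssim2^{-i}.
\end{equation}
Let $\chi(w)=r^4(r+\rho(w,a))^{-4}$. Write $h=h_1+h_2$, where $h_2$ is the part
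of \eqref{rep} with $\rho(z)\le r$. By \eqref{shell} and \eqref{holder},
\[
|h_2(a)|\lesssim iH^*(a),\qquad
|h_1(w)-h_1(a)|\lesssim\big(\rho(w,a)/r\big)^{1/2}(H^*(w)+H^*(a)).
\]
Next, $\int h_2\chi\,d\mu=\int_{\rho\le r}\mathsf h\,
\overline{\mathcal T\chi}\,d\lambda'$, and
\[
|\mathcal T\chi(z)|\le\chi(z)\mathsf d(z)
+\int|E(z,w)||\chi(w)-\chi(z)|\,d\mu(w).
\]
Put $s=\rho(z,w)/r$. For $\rho(z)\le r$ the triangle inequality gives
\[
|\chi(w)-\chi(z)|\lesssim\chi(w)(s^{1/2}+s^4)
\lesssim\chi(w)\min\{s^{1/2},s^{-1}\}\big(\rho(z,w)/\rho(z)\big)^5 .
\]
Integrating first in $z$ by means of \eqref{shell}, we obtain
$|\int h_2\chi\,d\mu|\lesssim\int\chi G\,d\omega$. Now average the identity
\[
h(a)=h(w)-h_2(w)-(h_1(w)-h_1(a))+h_2(a)
\]
against $\chi\,d\mu$. By \eqref{doubling},
\[
|h(a)|\lesssim iH^*(a)+\frac1{\mu(B(a,r))}\int\chi^{3/4}G\,d\omega
\lesssim iH^*(a)+\mathcal MG(a).
\]
Since $i\lesssim1+\log^+(1/\mathsf d(a))$, this proves \eqref{cotlar}.

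\section{The Koszul complex and operator estimates}\label{koszul}

Let $\beta\ge b$ be a majorant of both $g$ and $V$. Put $W=e^{-cV}$, where
$c>0$ is so small that $|W(z)/W(w)|\lesssim D(z,w)^{1/8}$. Then
$\rho^j|T^jW^{\pm1}|\lesssim|W|^{\pm1}\beta^{j/m}$ for $j\le m$.

We use Charpentier's operators \cite{Cha} in the form computed in
\cite[``Ameliorated kernels'']{CSW}. For each integer $s>n$, a right inverse of
$\db$ on smooth closed $(0,q+1)$-forms on the closed ball is given by
\[
\mathsf Cu(z)[v_1,\dots,v_q]=\int\Phi_{n,s}^q(w,z)\,
u(w)[w-z,v_1,\dots,v_q]\,dV(w).
\]
Here $\Phi^q_{n,s}$ is invariant under simultaneous rotation of $w$ and $z$,
and
\[
|\Phi_{n,s}^q(w,z)|\lesssim
\frac{\rho(z,w)^{n-1-q}\rho(w)^q}{(\rho(z,w)|\varphi_z(w)|)^{2n}}
\Big(\frac{\rho(w)}{\rho(z,w)}\Big)^{s-n}.
\]
So $\mathsf C$ commutes with $T$, and \eqref{metric} gives
\begin{equation}\label{kernel}
|\mathsf Cu(z)|\lesssim\int\Big(\frac{\rho(w)}{\rho(z,w)}\Big)^s
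\Big(\frac{\rho(z)}{\rho(z,w)}\Big)^{q/2}
\frac{|u(w)|\,d\lambda(w)}{|\varphi_z(w)|^{2n-1}} .
\end{equation}
Take $s$ large. By dilation, mollification and dominated convergence, the
identity $\db\mathsf Cu=u$ extends, in the sense of distributions, to
continuous closed forms with $|uW|\lesssim1$. Put
$\mathsf Ku=W\mathsf C(u/W)$.

\begin{lemma}\label{K}
Let $u$ be a $\beta$-regular $(0,q+1)$-form with $|u|\lesssim e$. Then
$\mathsf Ku$ is $\beta$-regular. If $q\ge1$, then also $|\mathsf Ku|\lesssim e$.
\end{lemma}

\begin{proof}
By \eqref{kernel} and \eqref{shell},
\[
|\mathsf Ku(z)|\lesssim\sum_k2^{(k-k(z))q/2}
\Big|\frac{W(z)}{W(z^k)}\Big|e(z^k).
\]
For $q\ge1$ this is $O(e(z))$, because $\frac12-\frac18>\frac14$. For $q=0$,
write $b_j=b(z^j)^p$ and insert the definition of $e$. Since
$|W(z^j)/W(z^k)|\lesssim2^{(k-j)/8}$ for $j\le k$, \eqref{damp} gives
\[
|\mathsf Ku(z)|\lesssim\sum_jb_j\Big|\frac{W(z)}{W(z^j)}\Big|
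\lesssim\sum_jb_j\exp\Big(-cc_0\sum_{i=j}^{k(z)}b_i\Big)\le\frac1{cc_0}.
\]
For $1\le j\le m$ we have $T^j\mathsf C(u/W)=\mathsf CT^j(u/W)$ and
$|T^j(u/W)|\lesssim|W|^{-1}\rho^{-j}\beta^{j/m}$. Therefore
\[
|W(z)|\rho(z)^j|T^j\mathsf C(u/W)(z)|\lesssim
\sum_k2^{(k-k(z))(j-1/8)}\beta(z^k)^{j/m}\lesssim\beta(z)^{j/m}.
\]
Leibniz' rule completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{pos}]
As in \cite{AC}, work in the exterior algebra generated by $\C^N$ and the
$d\overline{z_j}$. There $\db$ and $\Lambda_g$ anticommute. The forms
$\Omega_q=\Phi\wedge(\db\Phi)^q$ satisfy $\Lambda_g\Omega_0=1$ and
$\db\Omega_q=\Lambda_g\Omega_{q+1}$. Define
\[
u_n=\Omega_n,\qquad u_q=\Omega_q+\Lambda_g\mathsf Ku_{q+1}\quad(0\le q<n).
\]
Downward induction, using Proposition \ref{Phi} and Lemma \ref{K}, shows that
each $u_q$ is $\beta$-regular, and that $|u_q|\lesssim e$ for $q\ge1$. It also
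shows that $\db u_q=\Lambda_g(\Omega_{q+1}-u_{q+1})=0$. Thus $f=u_0$ is
holomorphic and bounded, $g\cdot f=1$, and $\rho^m|R^mf|\lesssim\beta$. By
\eqref{OF}, the components of $f$ are multipliers.
\end{proof}

\section{The Siegel domain}\label{siegel}

We now assume the hypotheses of Theorem \ref{neg}. Put $t=1$ if $p\sigma=1$,
and otherwise fix $1<t<\min\{2,p\sigma\}$. The Cayley transform
$(w,\zeta)\mapsto(\frac{1-w}{1+w},\frac{2\zeta}{1+w})$ identifies the ball with
$\U=\{z=(w,\zeta):\re w>|\zeta|^2\}$. Let $o=(1,0)$ and
\[
K(z,z')=\tfrac12(w+\overline{w'})-\langle\zeta,\zeta'\rangle,\qquad
\varrho(z)=K(z,z).
\]
Then $D(z,z')=|K(z,z')|^2/(\varrho(z)\varrho(z'))$. Our functions will depend
only on $w$ and the first coordinate of $\zeta$, and our curves will lie in the
corresponding $\C^2$. We therefore write $\zeta$ as a scalar. The other
coordinates enter only through $K$ and $\lambda$.

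\emph{Affine maps} are the compositions of Heisenberg translations with the
maps $(w,\zeta)\mapsto(|c|^2w,c\zeta)$, $c\ne0$. They multiply $K$ by positive
constants and preserve $\varrho\,\partial_w$. A \emph{disc} is an affine image
$\alpha(\{w=1\})$, parametrized by $\gamma(\xi)=\alpha(1,\xi)$,
$\xi\in\mathbb D$. A complex line that meets $\U$ cuts out either a disc or a
\emph{vertical line} $\{\zeta=\zeta_0\}$. A holomorphic function is
\emph{Schwartz} if it is smooth on $\overline\U$ and all its derivatives
decrease rapidly.

\subsection{An invariant seminorm}

For $u\ge0$ let $\|u\|_*$ be the least $C$ such that
$\int|h|^2u\varrho^td\lambda\le C\|h\|^2$ on the Hilbert space with reproducing
kernel $K^{-t}$. Equivalently, $\|u\|_*$ is the norm of the operator on
$L^2(u\lambda)$ with kernel
\[
\mathsf k(z,z')=\big(\sqrt{\varrho(z)\varrho(z')}/K(z,z')\big)^t,\qquad
|\mathsf k|=D^{-t/2}.
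\]
This quantity is monotone, subadditive, affine invariant, and at most
$\int u\,d\lambda$. Put $\mathsf N(g)=\|\varrho^m|\partial_w^mg|\|_*$.

Call $u$ \emph{localized} if $u\lesssim D(\cdot,o)^{-m/2}$. An example is
$\varrho^m|\partial_w^mg|$ for Schwartz $g$. Let
$\mathfrak m(v)=\int vD(\cdot,o)^{-t}d\lambda$. For localized $u$ we have
$\int uD(\cdot,z)^{-t}d\lambda\le C_uD(z,o)^{-t}$. View $\|u+v\|_*$ as the norm
of a $2\times2$ block operator, and bound the off-diagonal blocks by their
Hilbert-Schmidt norms. We obtain, for localized $u$, any $v\ge0$ and affine
$\alpha$,
\begin{equation}\label{max}
\begin{gathered}
\|u+v\|_*\le\max\{\|u\|_*,\|v\|_*\}+C_u\,\mathfrak m(v)^{1/2},\\
\mathfrak m(u\circ\alpha^{-1})\le C_uD(\alpha o,o)^{-t}.
\end{gathered}
\end{equation}
The maximum in \eqref{max} will keep the multiplier norm bounded through
arbitrarily many steps.

\subsection{Three lemmas}

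These are proved in the appendix. A holomorphic map $F:\U\to\C^2$ is
\emph{$M$-admissible} on a set of discs if $|F|\le M$ and, in the case $t=1$,
each of these discs satisfies
\[
\int_{\mathbb D}|(F\circ\gamma)'|^p(1-|\xi|^2)^{p-1}dA\le M^p .
\]

\begin{lemma}\label{trace}
If the components of $F$ are multipliers of $B_p^\sigma$, then there is $M$
such that $F$ is $M$-admissible on every disc on which $|1+w|$ varies by a
factor of at most $2$.
\end{lemma}

The next lemma is where $p<2$ is essential.

\begin{lemma}\label{thin}
Fix a disc $\gamma$, a point $z_*$ on it, a finite set $Y\subset\mathbb T$, and
$M,\varepsilon>0$. There is a continuous probability density $\psi$ on
$\mathbb T$, supported in a finite union $I$ of closed arcs that misses $Y$,
with $|I|<\varepsilon$ if $t=1$, such that
\[
\Big|\int F(\gamma(re^{i\theta}))\psi(\theta)\,d\theta-F(z_*)\Big|<\varepsilon
\]
for all $r$ close to $1$, uniformly over $F$ that are $M$-admissible on
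$\gamma$.
\end{lemma}

Given a disc $\gamma$, a union of arcs $I$, a number $A\ge2$ and an integer
$\nu$, define $r$ by $1-r^2=1/(A\nu)$. Put $a_k=\gamma(re^{2\pi ik/\nu})$ for
those $k$ with $e^{2\pi ik/\nu}\in I$. A \emph{row} is a family of affine maps
$\alpha_k$ with $\alpha_k(o)=a_k$. The points $a_k$ have a common height
$h=\varrho(a_k)$. Writing $|k-l|$ for distance modulo $\nu$, we have
\begin{equation}\label{sep}
|K(a_k,a_l)|=h\,\frac{|1-r^2e^{2\pi i(k-l)/\nu}|}{1-r^2}\gtrsim hA|k-l| .
\end{equation}

\begin{lemma}\label{row}
For localized $u$, every row satisfies
$\|\sum_ku\circ\alpha_k^{-1}\|_*\le\|u\|_*+C_u/A$.
\end{lemma}

\section{Joining and repeating}

For a small number $\delta_0$, to be fixed in Section \ref{example}, let
\[
X=\{y\in\C^2:|y|\le2,\ \min(|y_1|,|y_2|)\le\delta_0\},\qquad
\Delta(g)=\sup_\U\dist(g,X).
\]
If $\omega$ is a scalar function with $|\omega|\le1$, then
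$\Delta(\omega g)\le\Delta(g)$.

\subsection{Joining the discs in a fiber}

\begin{proposition}\label{join}
Let $g:\U\to\C^2$ satisfy $|g|\le3$, and let $g-x'$ be Schwartz. Suppose
$|x|\le1$ and $g=x$ on a finite union $V_0$ of discs. Let $Y$ be a finite union
of discs with disjoint closures, on each of which $g$ is a constant other than
$x$. Given $\varepsilon>0$ and a compact set $\mathcal K\subset\U$, there is
$\tilde g$ such that $\tilde g-x$ is Schwartz and:
\begin{enumerate}
\item $\tilde g=x$ on a connected set $V\supset V_0$ that consists of a
vertical line and finitely many discs;
\item $\tilde g=g$ on $Y$, and $|\tilde g-g|<\varepsilon$ on $\mathcal K$;
\item $\Delta(\tilde g-x)<\Delta(g-x)+\varepsilon$;
\item $\mathsf N(\tilde g)<\max\{\mathsf N(g)+C_0|x-x'|,\,C_0\}+\varepsilon$,
where $C_0$ depends only on $n,m,t$.
\end{enumerate}
\end{proposition}

\begin{proof}
Start with $c=g-x$. We replace $c$ finitely many times by $\omega(c+f)$. Each
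time, $\omega$ is taken from a family with $|\omega|\le1$ that tends to $1$ in
$C^\infty$ near $\overline Y$ and on compact subsets of $\U$. The correction $f$
equals $(\omega^{-1}-1)c$ on $Y$, and vanishes on the discs and lines where $c$
has already been made zero.

We can take $f$ to tend to $0$ in the Schwartz topology. Indeed, data $f_0$ on
the disc $\{w=1\}$ extend as
$\Omega(z)\,(f_0/\Omega)(1,2\zeta/(w+1))$. Here $\Omega$ is $e^{-\sqrt{w+1}}$
times the defining functions of the other lines involved, none of which meets
the closed disc. We add one such extension for each disc in $Y$. Thus (2) and
(3) will hold, and it remains to choose the factors $\omega$.

\emph{The vertical line.} Normalize $\zeta e^{-\sqrt{w+1}}$, and translate a
boundary point of maximal modulus to the origin. This gives a Schwartz function
$\omega_0$ with $|\omega_0|\le1=\omega_0(0)$ that vanishes on a line
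$\{\zeta=\zeta_0\}$, $\zeta_0\ne0$. Take
$\omega=\omega_0(w/|s|^2,\zeta/s)$ with $s\in\C$ large. Then
\[
\omega(c+f)=\omega(g-x'+f)+\omega(x'-x)
\]
is Schwartz and vanishes on $\{\zeta=s\zeta_0\}$. Its seminorm is at most
$\mathsf N(g)+\mathsf N(\omega_0)|x-x'|+o(1)$.

We choose $s$ generically, as follows. The \emph{horizontal lines} are the
affine images of $\{(y^2,y):y\in\mathbb R\}\subset\partial\U$. Those through
the origin lie in $\{\operatorname{Im}w=0\}$. The boundary circle of a disc
meets this plane in at most two points, unless the disc has the form
$\{w=\text{const}>0\}$. So on the boundary of each disc of $V_0$ we can pick a
point through which only finitely many horizontal lines meet $\overline Y$. For
$s$ outside finitely many real lines, each of these points is joined to the
boundary of $\{\zeta=s\zeta_0\}$ by a horizontal segment that misses
$\overline Y$.

\emph{Chains.} We treat these segments one at a time. After an affine map, the
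segment is $\{(y^2,y):0\le y\le1\}$. For a large integer $J$ put
$\epsilon=J^{-2}$, $y_i=i/J$, and
\[
K_i=K\big(\cdot,(y_i^2+\epsilon,y_i)\big),\qquad
\omega=\prod_{i=0}^J(1-\epsilon/K_i).
\]
Since $\re K_i\ge\frac12(\epsilon+|\zeta-y_i|^2)$, we have $|\omega|\le1$ and
\begin{equation}\label{chain}
\sum_i(\epsilon/|K_i|)^{3/4}\le C .
\end{equation}
Also $\omega\to1$ away from the segment. The function $\omega$ vanishes on the
discs $\{K_i=\epsilon\}$. Consecutive discs meet at
$(\epsilon+y_iy_{i+1},\frac12(y_i+y_{i+1}))\in\U$, and the last disc meets the
vertical line. The first is $\{w=\epsilon\}$. For small $\epsilon$ it meets the
given disc of $V_0$, which has the form $\{\zeta=aw\}$. This gives (1).

By \eqref{chain}, $|\partial_w^j\omega|\le C\sum_i\epsilon|K_i|^{-j-1}$ for
$1\le j\le m$. Put $v=\sum_i\epsilon\varrho^m|K_i|^{-m-1}$. Leibniz' rule gives
\[
\varrho^m|\partial_w^m(\omega(c+f))|\le
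\varrho^m|\partial_w^mc|+Cv+o(1)D(\cdot,o)^{-m},
\]
with $C$ independent of $g$. Indeed, the $i$th summand in a mixed term is
absorbed by $v$ where $|K_i|$ is below a small constant depending on $c$.
Elsewhere it is $O(\epsilon)D(\cdot,o)^{-m}$, and $J\epsilon\to0$.

Now use $t\ge1$ and $\varrho(z')\le2|K(z,z')|$, and sum over the dyadic shells
of $|K_i(z')|$. This gives
\[
\int\frac{\epsilon\varrho(z')^m}{|K_i(z')|^{m+1}}
\Big(\frac{\varrho(z')}{|K(z,z')|}\Big)^td\lambda(z')
\lesssim\frac{\epsilon}{|K_i(z)|}\log\frac{4|K_i(z)|}{\epsilon}
\lesssim\Big(\frac{\epsilon}{|K_i(z)|}\Big)^{3/4}.
\]
By \eqref{chain} and Schur's test, $\|v\|_*\le C$. Taking $z=o$ gives
$\mathfrak m(v)\lesssim J\epsilon^{3/4}\to0$. So (4) follows from \eqref{max}.
\end{proof}

\subsection{Repeating a configuration}

Let $\mathsf b=\varrho|w+1|^{-8}$.

\begin{proposition}\label{repeat}
Let $c:\U\to\C^2$ be Schwartz. Suppose that $c$ vanishes on a connected set $V$
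consisting of $\{\zeta=0\}$ and finitely many discs, and put
$q=|c|+\mathsf b^{1/2}$. Given a finite set $Z\subset V$, a localized $u$, and
$M,\varepsilon>0$, there are a finite set $\mathcal A$ of affine maps and a
finite set $\mathcal L$ of discs such that:
\begin{enumerate}
\item if $F$ is $M$-admissible on $\mathcal L$, then for some
$\alpha\in\mathcal A$ the oscillation of $F\circ\alpha$ on $Z$ is less than
$\varepsilon$;
\item at each point of $\overline\U$, the numbers $q\circ\alpha^{-1}$ with a
largest one omitted have sum less than $\varepsilon$;
\item $\|\sum_{\alpha}u\circ\alpha^{-1}\|_*<\|u\|_*+\varepsilon$.
\end{enumerate}
\end{proposition}

\begin{proof}
Choose a compact set $\mathcal K\subset V$ that contains relative neighborhoods
of $o$ and of all the intersection points of the lines in $V$. By normal
families and the maximum principle there is $\eta>0$ such that, for holomorphic
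$F$ with $|F|\le M$,
\begin{equation}\label{stable}
\max_{\mathcal K}|F|^2\le|F(o)|^2+\eta\quad\Longrightarrow\quad
\operatorname{osc}_ZF<\varepsilon .
\end{equation}
Indeed, a limit function with $\eta=0$ is constant on $\{\zeta=0\}$, and then
on each disc of $V$ in turn.

Let $A$ be large and let $\varepsilon_1$ be much smaller than $\eta^2/A$. We
construct finite sets $\mathcal L_i$ of discs and compact subsets $C_i$ of their
unions. Start with the single disc $\{w=1\}$ and $C_0=\{o\}$. Given
$\mathcal L_i$ and $C_i$, take a finite $\varepsilon_1$-net of $C_i$ in the
Bergman metric. For each net point $z_*$ in turn, choose a disc
$\gamma\in\mathcal L_i$ through $z_*$. Apply Lemma \ref{thin} with accuracy at
most $\varepsilon_1$, where $Y$ corresponds to the boundary points of $\gamma$
that lie on other discs constructed so far. Place a row $\{\alpha_k\}$ over
$I$, with the fixed $A$ and with $\nu$ very large, and add the images under
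$\alpha_k$ of the discs in $V$. When all net points have been used, we have
$\mathcal L_{i+1}$.

In the coordinates given by $\alpha_k$, the disc $\gamma$ has the equation
\begin{equation}\label{tilt}
\zeta=O(\nu^{-1/2})(w-1).
\end{equation}
So we can choose $C_{i+1}$ to contain the circles $\gamma(r\mathbb T)$ and to
come within $\varepsilon_1$ of every point of the new sets
$\alpha_k(\mathcal K)$. We stop after $n_A$ generations, where $n_A$ is
specified below. Let $\mathcal A$ be the union of all the rows, and let
$\mathcal L=\mathcal L_{n_A}$.

\emph{Proof of} (1). Suppose that (1) fails for $F$, and put
$S_i=\max_{C_i}|F|^2$. The function $|F|^2$ is Lipschitz in the Bergman metric.
So some net point satisfies $|F(z_*)|^2\ge S_i-O(\varepsilon_1)$. At the points
of its row, \eqref{stable} gives
$|F(a_k)|^2\le S_{i+1}-\eta+O(\varepsilon_1)$. Hence
$|F|^2\le S_{i+1}-\eta/2$ on an arc of $\gamma(r\mathbb T)$ about each $a_k$,
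of angular length $c_M\eta/(A\nu)$. For large $\nu$, these arcs have
$\psi$-measure at least $c_M'\eta/A$. On the rest of the circle,
$|F|^2\le S_{i+1}$. Lemma \ref{thin} now gives
\[
S_i-O(\varepsilon_1)\le\int|F(\gamma(re^{i\theta}))|^2\psi\,d\theta
\le S_{i+1}-\frac{c_M'\eta^2}{2A}.
\]
Thus $S_{i+1}\ge S_i+c_M'\eta^2/(4A)$. Since $0\le S_i\le M^2$, this is
impossible if $n_A=\lceil C'A\rceil$ with $C'$ large. The constant $C'$ does not
depend on $A$.

\emph{Proof of} (2). We have $q\circ\alpha_k^{-1}\lesssim(h/|K(\cdot,a_k)|)^3$.
By \eqref{sep}, the terms of one row other than that of the nearest $a_k$ have
sum at most $C_1A^{-3}$. As $\nu\to\infty$, the sum over the whole row tends to
$0$ uniformly outside any neighborhood of $\gamma(I)$. In particular it does so
on the boundaries of the other existing discs. It also tends to $0$ on
$\gamma(\mathbb T)$, by \eqref{tilt} and because $c=0$ on $\{\zeta=0\}$. We
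choose the numbers $\nu$ so that all such errors together are less than
$A^{-3}$.

Let $Q$ be the sum of the terms $q\circ\alpha^{-1}$ constructed so far.
Consider the boundary of a new disc $\alpha_k(L)$, where $L\subset V$. There the
term of $\alpha_k$ vanishes, and the rest of its row contributes at most
$C_1A^{-3}$. The earlier terms are close to their values on $\gamma(I)$. By
induction, $Q\le iC_1A^{-3}+A^{-3}$ on the boundaries of the discs in
$\mathcal L_i$. So a new row is non-negligible only where the earlier terms
have sum $O(n_AA^{-3})$. It follows that the sum in (2) is
$O(n_AA^{-3})=O(A^{-2})$.

\emph{Proof of} (3). By \eqref{max}, a row satisfies
$\mathfrak m(\sum_ku\circ\alpha_k^{-1})\le C_{u,\gamma}|I|\nu^{1-t}$ for large
$\nu$. This is as small as we wish. We take $|I|$ small if $t=1$, and $\nu$
large if $t>1$. Lemma \ref{row} and \eqref{max}, applied to each new row, bound
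the norm in (3) by $\|u\|_*+C_u/A$ plus an arbitrarily small error. Finally,
take $A$ large.
\end{proof}

The sum of the copies of $c$ is only approximately constant on the discs that
will be needed later. The next lemma makes it exactly constant there.

\begin{lemma}\label{sum}
Fix finitely many nonzero vectors $y_l\in\C^2$ and $\varepsilon'>0$. In
Proposition \ref{repeat} we can arrange that, in addition to (1) and (2), there
is a Schwartz function $\tilde c$ with
\[
\Big|\tilde c-\sum_\alpha c_\alpha\Big|<\varepsilon',\qquad
\mathsf N(\tilde c)<\mathsf N(c)+\varepsilon',\qquad
\tilde c=y_l\text{ wherever some }c_\alpha=y_l .
\]
Here $c_\alpha=c\circ\alpha^{-1}$.
\end{lemma}

\begin{proof}
Take a polynomial $\kappa$ with $\kappa(0)=0$ and $\kappa(y_l)=1$ for all $l$.
Put
\[
\kappa_\alpha=\kappa(c_\alpha),\qquad
P_\alpha=\prod_{\alpha'\ne\alpha}(1-\kappa_{\alpha'}),\qquad
\tilde c=\sum_\alpha\frac{c_\alpha P_\alpha}{1-\kappa_\alpha(1-P_\alpha)} .
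\]
By (2), the denominators are $1+O(\varepsilon)$, and
$\Psi=\tilde c-\sum c_\alpha$ is $O(\varepsilon)$. Where $c_\alpha=y_l$, the
term of $\alpha$ equals $y_l$ and all other terms vanish.

The function $\Psi$ is a holomorphic function of the vector
$(c_\alpha)\in\ell^1$. It is bounded on a ball of fixed radius about each value
of this vector, independently of $\mathcal A$. We also have
$\varrho^j|\partial_w^jc|\lesssim\mathsf b^j$, and
$\sum_\alpha\mathsf b_\alpha^{1/2}\lesssim1$ by (2), where
$\mathsf b_\alpha=\mathsf b\circ\alpha^{-1}$. The chain rule and H\"older's
inequality give
\[
\varrho^m|\partial_w^m\Psi|\lesssim\Big(\sum\mathsf b_\alpha\Big)^m
\lesssim\sum\mathsf b_\alpha^{m/2}.
\]
By Cauchy's estimates the left side is also $O(\varepsilon)$. Hence it is at
most $C_2\sum\min\{\varepsilon,\mathsf b_\alpha^{m/2}\}$, with $C_2$
independent of $\mathcal A$ and $\varepsilon$. Apply Proposition \ref{repeat}
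with
\[
u=\varrho^m|\partial_w^mc|+C_2\min\{\varepsilon,\mathsf b^{m/2}\}.
\]
The last term has integral tending to $0$ with $\varepsilon$, so (3) completes
the proof.
\end{proof}

\section{The counterexample}\label{example}

\subsection{A rigid family of curves}

Let $\chi(w)=c_1e^{-\sqrt{w+1}}$ and $\phi=(w-1)\chi$, with $c_1>0$ so small
that $|\chi|,|\phi|\le1$ for $\re w\ge0$. Choose $0<r_0<1$ so that $\phi$ has a
holomorphic inverse on $|\xi|\le r_0$ with values in $|w-1|<\frac12$. Put
\[
\delta_0=(r_0/20)^2,\qquad y^0=(10\delta_0,10\delta_0).
\]
Choose vectors $v_i=v_{i,1}(1,s_i)$, with distinct slopes $s_i$, that are dense
in the union of the tori $\{|y_1|=1,\,|y_2|=\delta_0\}$ and
$\{|y_1|=\delta_0,\,|y_2|=1\}$. For numbers $\epsilon_l>0$ define curves in $X$
by
\[
\Gamma_i=\phi\,v_i,\qquad\Gamma_l'=(\epsilon_l\chi,\delta_0\phi).
\]
For $i\le l$ put $w_{il}'=1+\epsilon_ls_i/\delta_0$ and
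$\xi_{il}=\epsilon_l\chi(w'_{il})/v_{i,1}$. The two curves meet at the
\emph{node}
\[
\Gamma_l'(w_{il}')=\xi_{il}v_i=\Gamma_i(w_{il}),\qquad
w_{il}=\phi^{-1}(\xi_{il}).
\]
Let $\epsilon_l$ decrease so fast that these parameters lie in
$|w-1|<\frac12$, the nodes are distinct, and their norms have sum at most
$\delta_0$.

\begin{lemma}\label{rigid}
There are no uniformly bounded holomorphic maps $F_i,F_l'$ on $|w-1|<\frac12$
such that $(\Gamma_i-y^0)\cdot F_i=1$ and $F_i(w_{il})=F_l'(w_{il}')$ for all
$i\le l$.
\end{lemma}

\begin{proof}
Suppose there are, and write $F_i(\phi^{-1}(\xi))=\sum_ka_k(i)\xi^k$. Then
$|a_k(i)|\le Mr_0^{-k}$. We claim that $a_k(i)=P_k(v_i)$ for a homogeneous
polynomial $P_k$ of degree $k$. Assume this in degrees below $k$. The functions
$E_l=F_l'-\sum_{j<k}P_j\circ\Gamma_l'$ are uniformly bounded, and as
$l\to\infty$,
\[
E_l(1+\epsilon_ls_i/\delta_0)
=a_k(i)\big(\epsilon_l\chi(1)/v_{i,1}\big)^k+O(\epsilon_l^{k+1}).
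\]
Any divided difference of order $k+1$ of the left side, with respect to the
slopes, is $O(\epsilon_l^{k+1})$ by Cauchy's estimates. Divide by
$\epsilon_l^k$ and let $l\to\infty$. We find that $a_k(i)/v_{i,1}^k$ is a
polynomial of degree at most $k$ in $s_i$. This proves the claim.

Now $|P_k|\le Mr_0^{-k}$ on both tori. So the coefficients of $P_k$ are at most
$M(r_0\sqrt{\delta_0})^{-k}=M(20\delta_0)^{-k}$. Hence $P=\sum P_k$ converges
on a polydisk that contains $y^0$. The identity $(y-y^0)\cdot P(y)=1$ holds on
infinitely many lines through $0$, and therefore holds identically. Taking
$y=y^0$ gives a contradiction.
\end{proof}

\subsection{Identifying finitely many nodes}

Fix $J$. List the nodes with $i\le l\le J$ as $x_1,\dots,x_{J'}$, in order of
increasing $l$, and put $x_0=0$. Let $\Gamma(w)$ be a sum of widely separated
vertical translates of the $2J$ curves with indices at most $J$. Add small
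multiples of translates of $\chi$ times Lagrange polynomials, so that
$\Gamma(w_j)=\Gamma(w_j')=x_j$ exactly. Here $w_j$ and $w_j'$ are the two
translated parameters of the node $x_j$.

Regard $\Gamma$ as a function on $\U$. It equals $x_j$ on the union $V_j$ of the
discs $\{w=w_j\}$ and $\{w=w_j'\}$. Let $\mathcal K$ be the union of the $2J$
corresponding translates of $\{|w-1|\le\frac12,\ \zeta=0\}$. If the separation
is large, then on each of these sets $\Gamma$ is within $1/J$ of the
corresponding curve. Moreover $\Delta(\Gamma)<\delta_0$, and \eqref{max} gives
$\mathsf N(\Gamma)<C_3$ with $C_3$ independent of $J$. We may assume that
$C_3>C_0$.

\begin{proposition}\label{stage}
For $0\le j\le J'$ there are a map $g^j$ with $g^j-x_j$ Schwartz, a finite set
$\mathcal T_j$ of affine maps, and a finite set $\mathcal L_j$ of discs, such
that:
\begin{enumerate}
\item $|g^j\circ\tau-\Gamma|<1/J$ on $\mathcal K$ for all
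$\tau\in\mathcal T_j$;
\item $g^j=x_l$ on $\tau(V_l)$ for all $l>j$ and $\tau\in\mathcal T_j$, and all
these discs have disjoint closures;
\item if $F$ is $J$-admissible on $\mathcal L_j$, then there is
$\tau\in\mathcal T_j$ such that
$|F(\tau(w_l,0))-F(\tau(w_l',0))|<1/J$ for all $l\le j$;
\item $\Delta(g^j)<\delta_0+2\sum_{l\le j}|x_l|$ and
$\mathsf N(g^j)<C_3+C_0\sum_{l\le j}|x_l-x_{l-1}|$.
\end{enumerate}
\end{proposition}

\begin{proof}
Take $g^0=\Gamma$, $\mathcal T_0=\{\mathrm{id}\}$ and
$\mathcal L_0=\emptyset$. Given stage $j-1$, apply Proposition \ref{join} with
$x=x_j$ and $V_0=\bigcup_\tau\tau(V_j)$. For $Y$ take the union of the discs
$\tau(V_l)$ with $l>j$, and for the compact set take
$\bigcup_\tau\tau(\mathcal K)$. Translate everything so that the vertical line
is $\{\zeta=0\}$.

Next apply Proposition \ref{repeat} and Lemma \ref{sum} to $c=\tilde g-x_j$.
Take $M=J$ and $y_l=x_l-x_j$ for $l>j$, and let $Z$ consist of all the points
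$\tau(w_j,0)$ and $\tau(w_j',0)$. Put
\[
g^j=x_j+\tilde c,\qquad
\mathcal T_j=\{\alpha\tau:\alpha\in\mathcal A,\ \tau\in\mathcal T_{j-1}\},
\qquad
\mathcal L_j=\mathcal L\cup\bigcup_{\alpha}\alpha(\mathcal L_{j-1}).
\]
Choose $\varepsilon$ below every $|y_l|$ and below the minimum of $q$ on
$\bigcup_\tau\tau(\mathcal K)$. Then Proposition \ref{repeat}(2) shows that on
$\alpha\tau(\mathcal K)$ the terms other than $c_\alpha$ are negligible. It
also shows that the closed discs in (2) that belong to different $\alpha$ are
disjoint. With sufficiently small errors we obtain (1), (2) and (4).

For (3), first choose $\alpha$ so that $F\circ\alpha$ has oscillation less than
$1/J$ on $Z$. Then apply the induction hypothesis to $F\circ\alpha$. The
resulting $\tau$ identifies the first $j-1$ pairs, and the $j$th pair lies in
$Z$ whichever $\tau$ is chosen.
\end{proof}

\subsection{Proof of Theorem \ref{neg}}

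Let $c^J=g^{J'}-x_{J'}$, and write $\mathcal T^J$ and $\mathcal L^J$ for the
sets at the last stage. Then $c^J$ is Schwartz, $\Delta(c^J)\le4\delta_0$, the
seminorms $\mathsf N(c^J)$ are bounded, and $x_{J'}\to0$ as $J\to\infty$.
Define
\[
G=\sum_Jc^J\circ\alpha_J^{-1},\qquad
\alpha_J(w,\zeta)=(i\theta_J+r_Jw,\sqrt{r_J}\,\zeta),
\]
with parameters chosen successively as follows.

Take $\theta_J$ so large that the earlier terms have sum less than
$2^{-J}\delta_0$ on a small neighborhood $U_J$ of $(i\theta_J,0)$. We require
that $U_J$ be disjoint from the earlier neighborhoods, and that $|1+w|$ vary by
a factor of at most $2$ on it. Then take $r_J$ so small that the $J$th term is
less than $2^{-J}\delta_0$ outside $U_J$, and that $\alpha_J$ maps
$\mathcal L^J$ and the sets $\tau(\mathcal K)$, $\tau\in\mathcal T^J$, into
$U_J$. It follows that $\Delta(G)\le5\delta_0$. Hence $G$ is bounded and
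$|G-y^0|\ge4\delta_0$.

\emph{The components of $G$ are multipliers.} In the Siegel coordinates,
\[
\rho=\frac{4\varrho}{|1+w|^2},\qquad
R=\frac{w^2-1}2\,\partial_w+\frac{1+w}2\,\zeta\partial_\zeta .
\]
Consequently
\[
\rho^m|R^m(c^J\circ\alpha_J^{-1})|\le
\big(2^m\varrho^m|\partial_w^mc^J|+C_Jr_JD(\cdot,o)^{-m}\big)
\circ\alpha_J^{-1}.
\]
If the $r_J$ are small enough, then \eqref{max} gives $\|u\|_*<\infty$ for the
bounded function $u=\rho^m|R^mG|$. The Cayley transform changes $\mathsf k$ only
by unimodular factors. So $d\mu=u\rho^td\lambda$ is Carleson for
$B_2^{t/2}(\B)$, and in particular $\mu(B(a,r))\lesssim r^t$.

If $t=1$, the operator $\mathcal T$ associated with $\mu$ is bounded from
$L^2(\mu)$ to $L^2(\lambda')$, and from $L^\infty$ to $L^\infty$. Since
$p'>2$, interpolation gives \eqref{dual}. If $t>1$, then \eqref{rep},
\eqref{shell} and H\"older's inequality give
\[
|h(z)|^p\lesssim\Big(\sum_kH(z^k)\Big)^p
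\lesssim\rho(z)^{t-p\sigma}\sum_k2^{k(t-p\sigma)}H(z^k)^p,
\]
and \eqref{simple} applies. In both cases $u\in\mathcal C$. Since
$u^p\lesssim u$, the components of $G$ are multipliers by \eqref{OF}.

\emph{There is no solution.} Suppose that $(G-y^0)\cdot F=1$. Assume that the
components of $F$ are multipliers if $t=1$, and that they are bounded and
holomorphic if $t>1$. By Lemma \ref{trace}, $F\circ\alpha_J$ is $J$-admissible
on $\mathcal L^J$ for all large $J$. Choose $\tau_J$ by Proposition
\ref{stage}(3), and restrict $F\circ\alpha_J\circ\tau_J$ to the $2J$ pieces of
$\mathcal K$. On each piece, $G\circ\alpha_J\circ\tau_J$ is within $o(1)$ of
the corresponding curve. A diagonal subsequence converges to maps $F_i,F_l'$ of
the kind excluded by Lemma \ref{rigid}. Thus the two components of $G-y^0$ have
the required properties. $\square$

\begin{remark}
When $t=1$, the components of $G$ also multiply $H_n^2$, since $u^2\lesssim u$.
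By \cite{CSW}, the equation $(G-y^0)\cdot F=1$ then has bounded holomorphic
solutions. So for $p<2$ the obstruction on the critical line lies in the
smoothness required of the solution.
\end{remark}

\section{Appendix}

\subsection{Proof of Lemma \ref{trace}}

We may assume that $t=1$. In the ball, a disc has the form
$\gamma(\xi)=a+\xi\sqrt{\rho(a)}\,v$, where $v$ is a unit vector orthogonal to
$a$. Since $\rho=4\varrho/|1+w|^2$, our hypothesis implies that this
parametrization differs from the Siegel one by an automorphism of $\mathbb D$
from a fixed compact set. So we may use it instead.

Let $b$ be a majorant of $F$, and put
$y=\sqrt{\rho(a)}\langle v,z\rangle/(1-\langle a,z\rangle)$. Then
\begin{gather*}
1-\langle\gamma(\xi),z\rangle=(1-\langle a,z\rangle)(1-\xi y),\\
|y|^2\le2\rho(a)/\rho(z,a),\qquad1-|y|^2\ge D(z,a)^{-1}.
\end{gather*}
Differentiating \eqref{rep} gives
$(1-|\xi|^2)|(F\circ\gamma)'(\xi)|\lesssim\int\kappa(z,\xi)b(z)\,d\lambda(z)$,
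where
\[
\kappa(z,\xi)=\Big(\frac{\rho(z)}{\rho(z,a)}\Big)^{m+1}
\frac{|y|(1-|\xi|^2)}{|1-\xi y|^{m+2}} .
\]
With $w=\gamma(\xi)$ we have
$\kappa\lesssim(\rho(z)/\rho(z,w))^{m+1}(\rho(w)/\rho(z,w))^{1/2}$. Hence
$\int\kappa\,d\lambda\lesssim1$ by \eqref{shell}. Treating the cases
$|y|\le\frac12$ and $|y|>\frac12$ separately, we also get
\[
\int_{\mathbb D}\frac{\kappa(z,\xi)\,dA(\xi)}{1-|\xi|^2}\lesssim
\Big(\frac{\rho(z)}{\rho(z,a)}\Big)^{m+1}\frac{|y|}{(1-|y|^2)^m}
\lesssim\frac{\rho(z)\rho(a)^{1/2}}{\rho(z,a)^{3/2}} .
\]
By H\"older's inequality, the integral in the definition of admissibility is at
most a multiple of $\rho(a)^{1/2}\int\rho(z,a)^{-3/2}b^p\rho\,d\lambda$. This is
bounded, because $b^p\rho\,d\lambda$ gives mass $O(r)$ to $B(a,r)$.

\subsection{Proof of Lemma \ref{thin}}

Let $f=F\circ\gamma$. Since $f$ is bounded, it suffices to prove the estimate
for its boundary values, and we may perturb $\psi$ slightly in $L^1$. After an
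automorphism of $\mathbb D$, which changes $M$ by a fixed factor, we may assume
that $z_*=\gamma(0)$. If $t>1$, a perturbation of the constant density will do.

Let $t=1$. Fix an even integer $j\ge p'$ and an integer $Q>2j$. For parameters
$\Lambda$ and $N\ge\Lambda^2$, put $a=\Lambda/\sqrt N$ and consider the Riesz
products
\[
\psi_k=\prod_{i=1}^k(1+a\cos Q^i\theta),\qquad k\le N .
\]
All integrals are taken with respect to normalized measure. By lacunarity, the
integral of a product of polynomials of degree at most $j$ in the functions
$\cos Q^i\theta$ factors. So $\|\psi_k\|_{p'}\le e^{C\Lambda^2}$. The
inequality $\sqrt{1+x}\le1+x/2-x^2/16$ for $|x|\le1$ likewise gives
$\int\psi_N^{1/2}\le e^{-\Lambda^2/32}$. Thus the set $\{\psi_N>1\}$ has measure
at most $e^{-\Lambda^2/32}$, and it carries all but $e^{-\Lambda^2/32}$ of the
mass of $\psi_N$. Fix $\Lambda$ large.

The difference $\psi_k-\psi_{k-1}$ has frequencies of modulus between $Q^k/2$
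and $2Q^k$, and its $L^{p'}$ norm is at most $ae^{C\Lambda^2}$. Writing $M_p$
for integral means, we obtain
\[
\Big|\int f\psi_N-f(0)\Big|\lesssim
ae^{C\Lambda^2}\sum_{k=1}^NQ^{-k}M_p(1-Q^{-k},f')
\lesssim\Lambda e^{C\Lambda^2}MN^{\frac1{p'}-\frac12}.
\]
The last step uses H\"older's inequality and admissibility. Since $p'>2$, the
right side tends to $0$ as $N\to\infty$. Finally, cut $\psi_N$ off to a finite
union of arcs in $\{\psi_N>1\}$ that misses $Y$, and renormalize.

\subsection{Proof of Lemma \ref{row}}

The norm in question is that of the operator on $\bigoplus_kL^2(u\lambda)$ with
kernels $\mathsf k(\alpha_kz,\alpha_lz')$. The diagonal blocks have norm
$\|u\|_*$. For $k\ne l$ put $d=|K(a_k,a_l)|/h$ and $s=|w+1|+|w'+1|$. We claim
that
\begin{equation}\label{block}
\mathsf k(\alpha_kz,\alpha_lz')=
\mathsf k(a_k,a_l)\big(\varrho(z)\varrho(z')\big)^{t/2}
+O\big((s/d)^{t+1/2}\big).
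\end{equation}
If $s/d$ is small, this follows from
$K(\alpha_kz,\alpha_lz')=K(a_k,a_l)(1+O(\sqrt{s/d}))$. Otherwise both sides are
$O(1+(s/d)^t)$. Since $u$ is localized, \eqref{sep} and Schur's test show that
the errors in \eqref{block} form an operator of norm $O(C_uA^{-3/2})$.

The main terms form the tensor product of a fixed rank one operator with the
off-diagonal part of the matrix $[\mathsf k(a_k,a_l)]$. If $t>1$, this part has
norm $O(A^{-t})$ by \eqref{sep}. If $t=1$, the matrix is a compression of the
circulant $[(1-r^2)/(1-r^2e^{2\pi i(k-l)/\nu})]$. The eigenvalues of the
circulant are
\[
\frac{r^{2j}}{A(1-r^{2\nu})}=1+O(1/A),\qquad0\le j<\nu .
\]
So the off-diagonal part has norm $O(1/A)$, and the lemma follows.

\end{document}
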